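\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\T}{\mathbf T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\Loc}{\operatorname{Loc}}
\newcommand{\loc}[1]{\langle\!\langle #1\rangle\!\rangle}

\begin{document}
\title{Weak universality of dynamical $\Phi^4_4$: a non-Gaussian limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
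\maketitle

\begin{abstract}
We study $O(n)$-symmetric phase coexistence models in four space dimensions, where the
$\Phi^4$ equation is scaling critical. The driving field has finite range of dependence
and need not be Gaussian. Suppose that the potential has an inverted pitchfork bifurcation
and that $n$ is large. We prove that, for a suitable noise variance asymptotic to
$16\pi^2/((n+8)|\log\eps|)$, the solutions viewed at scale $1/\eps$ converge locally in
time. The limit depends neither on the potential nor on the noise, and it is not Gaussian.
This constructs local solutions of the asymptotically free dynamical $\Phi^4_4$ model.
\end{abstract}

\section{Introduction}

For a field with values in $\R^n$, the dynamical $\Phi^4_d$ model is the formal equation
\begin{equation}\label{e:phi4}
\partial_t\Phi=\Delta\Phi+\lambda|\Phi|^2\Phi+\xi ,
\end{equation}
with $\xi$ a space-time white noise. The sign $\lambda<0$ is called defocusing and
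$\lambda>0$ focusing. For $d=2,3$ the equation is subcritical, and local solutions exist
for either sign \cite{DPD,Hai,Kup}. These solutions are universal. Following the work of
Hairer and Quastel on the KPZ equation \cite{HQ}, Hairer and Xu \cite{HX} derived
$\Phi^4_3$ from weakly nonlinear phase coexistence models with Gaussian noise, and Shen and
Xu \cite{SX} removed the Gaussian assumption. Later results cover non-polynomial potentials
\cite{FG} and the whole subcritical regime \cite{Duch}.

For $d=4$ the nonlinearity has the same strength at every scale, and none of these methods
applies. It is remarked in \cite{SX} that no non-trivial limit is expected from this
dimension on. For scalar defocusing Gibbs measures this is a theorem of Aizenman and
Duminil-Copin \cite{ADC}. Among critical stochastic PDEs, a non-Gaussian limit is known for
the linear multiplicative heat equation in the plane \cite{CSZ}. Gaussian limits are known
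for some equations with a Gaussian invariant measure \cite{CGT}. They were recently obtained
for the linear Anderson model in four dimensions, order by order by Gabriel and Rosati
\cite{GR} and in full by Deng and Shen \cite{DS}, who name $\Phi^4_4$ as a goal of their
programme.

Symanzik \cite{Sym} observed that the focusing $\Phi^4_4$ model is formally asymptotically
free. It has no Gibbs probability measure, and the construction of Gaw\k{e}dzki and
Kupiainen \cite{GK}, written for a hierarchical model, proceeds by analytic continuation.
For a local theory of the dynamics, no Gibbs measure is needed. We show that, when $n$ is
large, the focusing equation \eqref{e:phi4} has a non-Gaussian local solution in $d=4$, and
that the universality theorem of \cite{SX} holds for it.

The microscopic model is
\begin{equation}\label{e:micro}
\partial_tu=\Delta u-\nabla V_\theta(u)+\delta\,\zeta,\qquad u(0,\cdot)=0,
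\end{equation}
on $(\eps^{-1}\T)^4$, where $\T=\R/\mathbf Z$ and $u$ takes values in $\R^n$. We are
interested in
\begin{equation}\label{e:resc}
u_\eps(t,x)=(\eps\delta)^{-1}u(t/\eps^2,x/\eps).
\end{equation}
Distances in space-time are parabolic: $|(t,x)|=|t|^{1/2}+|x|$. The two assumptions involve
a constant $\kappa\ge1$.

\begin{assumption}\label{a:noise}
For each $\eps$, $\zeta$ is a continuous stationary $\R^n$-valued field on
$\R\times(\eps^{-1}\T)^4$ with the following properties.
\begin{enumerate}
\item Its law is invariant under the action of $O(n)$ on its values, and under $x\mapsto-x$.
\item $\int\E\,\zeta(0)\otimes\zeta(z)\,dz$ is the identity matrix.
\item Its restrictions to two sets at distance at least $1$ are independent.
\item $\|e\cdot\zeta(0)\|_{L^q}\le\kappa\sqrt q$ for unit vectors $e$ and $q\ge1$, and
$\|\sup_{|z|\le1}|\zeta(z)|\|_{L^q}\le\kappa\sqrt q$ for $q\ge n$.
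\end{enumerate}
\end{assumption}

For an example with $\kappa$ independent of $n$, take a vector of independent copies of a
smooth Gaussian field and multiply it by an independent bounded scalar field, both with the
required range and symmetry.

\begin{assumption}\label{a:pot}
$V_\theta$ is a polynomial with
$-\nabla V_\theta(u)=\theta u+|u|^2u+\sum_{k\ge2}a_k|u|^{2k}u$ and $\sum_k|a_k|\le\kappa$.
\end{assumption}

The potential may be confining. Only its behaviour near the origin matters. We write
$\cC^\alpha$ for the parabolic H\"older space of distributions on $\{t\le1\}\times\T^4$
defined in Section~\ref{s:limit}.

\begin{thm}\label{t:main}
There is an absolute constant $C$ such that, if $n\ge C\kappa^8$, the following holds for
some $c>0$ and all small $\lambda>0$. There is a random distribution $\Phi^\lambda$, which
is a function of a white noise and does not depend on $V$ or $\zeta$, with these properties.
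\begin{enumerate}
\item Under Assumptions \ref{a:noise} and \ref{a:pot} one can choose $\delta$ and $\theta$
with
\[
\delta^2|\log\eps|\to\frac{16\pi^2}{n+8},\qquad\theta=O(|\log\eps|^{-1}),
\]
together with processes $\Phi_\eps$ and stopping times $\tau_\eps\le1$, so that $u_\eps$
exists and equals $\Phi_\eps$ on $[0,\tau_\eps)$,
\begin{equation}\label{e:tau}
\P(\tau_\eps<t)\le(t+\eps^2)e^{-c/\lambda}\qquad(0<t\le1),
\end{equation}
and $\Phi_\eps\to\Phi^\lambda$ in law in $\cC^\alpha$ for every $\alpha\in(-2,-1)$.
\item Let $f\ge0$ be smooth, non-zero and compactly supported in $(0,1)\times\T^4$, and let
$\vartheta>0$. If $\lambda$ is small enough, the law of $\langle\Phi^\lambda_1,f\rangle$
is at total variation distance at least $e^{-\vartheta/\lambda}$ from every Gaussian law.
Here $\Phi^\lambda_1$ is the first component.
\end{enumerate}
\end{thm}

\begin{rmk}
The parameter $\lambda$ is the renormalised coupling at the unit scale. The process
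$\Phi_\eps$ continues $u_\eps$ beyond $\tau_\eps$ by means of a cutoff. Taking
$\vartheta<c$ in part 2 and comparing with \eqref{e:tau} shows that the cutoff is not the
source of non-Gaussianity. The theorem is local in time, and it makes no claim about small
$n$ or about the defocusing sign.
\end{rmk}

Here is the heuristic reason for taking $n$ large. The effective coupling at a length
$\ell<1$ should be
\[
g(\ell)\approx\Big(\frac1\lambda+\frac{n+8}{16\pi^2}\log\frac1\ell\Big)^{-1}.
\]
In a given parabolic cell of size $\ell$, the noise can trigger blow-up with probability
about $e^{-A/g(\ell)}$, with $A$ independent of $n$. This is a power of $\ell$ whose exponent
grows linearly in $n$, while there are $\ell^{-6}$ cells. So for large $n$ no cell at any
scale should see a large field, whereas for small $n$ we expect instant blow-up. The same
power counting is familiar for small instantons in gauge theory \cite{tH}.

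The proof uses a renormalisation group for the equation, as in Kupiainen \cite{Kup}, with
effective nonlinearities described by random kernels, as in Duch \cite{Duch}. Three further
ingredients handle criticality. First, the kernels are truncated at each step in a way that
preserves exact locality in the noise. This lets us keep all orders of the expansion without
enumerating Feynman diagrams. Second, we propagate moments of order $1/g$, with constants
that grow slowly enough in $n$ for the counting above to work. Third, since
$\sum_jg(2^{-j})$ diverges, the marginal terms have to be controlled beyond first order in
$g$. We use a chain rule along the solution for the coupling and the diffusion coefficients,
and orthogonality between scales for the noise. The limit is then identified by a diagonal
argument as in \cite{HS,SX}.

Section \ref{s:noise} contains an estimate for averages of non-Gaussian fields. Section
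\ref{s:rg} sets up the renormalisation group, and Section \ref{s:bounds} proves the bounds
on its trajectories. In Section \ref{s:limit} we tune the parameters and prove Theorem
\ref{t:main}.

\paragraph{Notation.}
For $M>0$ we put $Mz=(M^2t,Mx)$, and $k_M=M^{-6}k(\cdot/M)$ for a kernel $k$. Degrees of
polynomials in $z$ are parabolic. The ball $B(z,r)$ has past half $B^-(z,r)$, and $\one_+$
is the indicator of $\{t>0\}$. Functions on a torus are viewed as periodic functions. $G$ is
the heat kernel on $\R^4$, and we use the same letter for a kernel and for convolution with
it. Multilinear maps on $\R^n$ carry the operator norm. Moment exponents are even integers.
\emph{Constants in $\lesssim$ are absolute.} Constants in $O(\cdot)$ may depend on $n$,
$\kappa$ and a fixed moment exponent, but not on $\lambda$, $\eps$ or the scale. We always
take $\lambda$ small depending on $n$ and $\kappa$.

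\section{Averages of non-Gaussian fields}\label{s:noise}

\begin{lem}\label{l:avg}
Let $X$ be a centred field on $\R\times(\ell\T)^4$, with values in $\R^n$ or in the
$m$-linear maps on $\R^n$, $m\le3$. Suppose that its restrictions to sets at distance $3r$
are independent, where $r\ge1$. Let $1\le M\le\ell$, let $|f|\le1$ be supported in a ball of
radius $\lesssim M$, and set $I=M^{-3}\int fX$. Let $q\ge2n$.
\begin{enumerate}
\item If $\|X(y)\|_{L^p}\le ap^{s/2}$ for all $y$ and $2n\le p\le q$, with $s\in\{1,2\}$,
then
\[
\|I\|_{L^q}\lesssim ar^6\big(n^{s/2}\sqrt q+(s-1)M^{-3}q\big).
\]
\item If $X$ is $\R^n$-valued and $\|e\cdot X(y)\|_{L^p}\le a\sqrt p$ for all $y$, all $p$
and all unit vectors $e$, then $\|I\|_{L^q}\lesssim ar^6\sqrt q$.
\item In general,
$\|I\|_{L^q}\lesssim r^6\big(\sqrt q\sup_y\|X(y)\|_{L^2}+qM^{-3/2}\sup_y\|X(y)\|_{L^q}\big)$.
\end{enumerate}
\end{lem}

\begin{proof}
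The norm of $I$ is at most twice the maximum of its scalar evaluations on a $\frac18$-net of
the sphere. There are at most $17^{4n}$ of these and $q\ge2n$, so we may assume that $X$ is
scalar. Cut the support of $f$ into unit cells. Each cell is within distance $3r$, on the
torus, of $\lesssim r^6$ others. A greedy colouring therefore splits $M^3I$ into
$\lesssim r^6$ sums, each of $\lesssim M^6$ independent centred variables.

For part 1, symmetrise. The $q$-th moment of a sum of independent symmetric variables is
increasing in their even moments up to order $q$. We may thus replace each variable by a
constant times $\pm a(n^{s/2}+Y^{s/2})$, with a random sign and $Y$ exponential. The
inequalities of Khinchin and Bernstein give the claim. Part 2 is the same argument without
the term $n^{s/2}$. Part 3 follows from Rosenthal's inequality in the form
\cite[Thm.~4.1]{Pin}
\[
\Big\|\sum X_i\Big\|_{L^q}\lesssim\sqrt q\Big(\sum\E X_i^2\Big)^{1/2}
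+q\big\|\max|X_i|\big\|_{L^q}.\qedhere
\]
\end{proof}

We often need the supremum over $z$ in a unit ball of such an average, with $f$ depending
smoothly on $z$. By Sobolev's inequality it is bounded by the integrals of finitely many
$z$-derivatives, each of which is again an average of the same kind. So the same bounds hold
for the supremum.

\section{Effective equations and the renormalisation group}\label{s:rg}

\subsection{Kernels and scales}

Fix a kernel $K$ that equals $G$ near the origin, is smooth elsewhere, is even in $x$, is
supported in $\{t\ge0,|z|\le\frac14\}$, and annihilates polynomials of degree at most $2$
(see \cite[Sec.~5]{Hai}). Put $\rho=\delta_0-(\partial_t-\Delta)K$. This function is smooth,
convolution with it fixes polynomials of degree at most $2$, and $G*\rho=G-K$. For $L\ge4$
let
\[
\rho^{(k)}=\rho*\rho_{L^{-1}}*\dots*\rho_{L^{1-k}},\qquad\rho^{(0)}=\delta_0 .
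\]
The $i$-th factor after the first has Fourier transform at most
$1+C\min(1,|p|L^{-i})$. So the product of these factors grows at most polynomially in $p$,
and the $\rho^{(k)}$, $k\ge1$, are bounded in every $C^r$, uniformly in $k$ and $L$. They are
supported in $B(0,\frac13)$. We fix an even integer $L\ge100$ with
$\|\rho^{(k)}\|_{L^1}\le L/2$ for all $k$. By the moment conditions on $\rho$, the
$\rho^{(k)}$ converge to a smooth function $\omega$, with an error $\lesssim L^{-3k}$ in each
$C^r$.

Define
\[
S\phi=L^{-1}(\rho*\one_+\phi)(\cdot/L),\qquad Qf=\rho*\big(L^3f(L\,\cdot)\big),\qquad
\Gamma=G-G*\rho_L*\rho_L .
\]
Then $\Gamma=L^2(K_L+\rho_L*K_L)$. So $\Gamma$ is integrable, is supported in
$\{t\ge0,|z|\le L/2\}$, and annihilates polynomials of degree at most $2$. On functions that
vanish for $t\le0$,
\begin{equation}\label{e:split}
G=\Gamma+SGQ,\qquad\|S\phi\|_\infty\le\tfrac12\|\phi\|_\infty .
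\end{equation}
The powers $S^k$ and $Q^k$ are given by the same formulas as $S$ and $Q$, with $L^k$ and
$\rho^{(k)}$ in place of $L$ and $\rho$.

\emph{Level $j$} is the space $\R\times(L^j\T)^4$. A field $\phi$ at level $j$ represents the
macroscopic field $L^j\phi(L^j\cdot)$, and a force $f$ represents $L^{3j}f(L^j\cdot)$. Let
$N$ be given by $L^{-N-1}<\eps\le L^{-N}$. Let $\xi_N$ be the force at level $N$ representing
$\one_+\eps^{-3}\zeta(\cdot/\eps)$, and put $\xi_j=Q^{N-j}\xi_N$. We also allow $N=\infty$. In
that case the noise is white, and $\xi_j$ is $\omega$ convolved with $\one_+\xi$, written at
level $j$.

Finally, we set
\begin{equation}\label{e:param}
\beta=\frac{(n+8)\log L}{16\pi^2},\qquad\gamma_j=\frac1{\lambda^{-1}+\beta j},\qquad
\eta=c_2n^{-1/4},\qquad R_j=\Big(\frac{c_1\eta}{\gamma_j}\Big)^{1/2}.
\end{equation}
The small absolute constants $c_1,c_2$ are fixed in Section \ref{s:close}. Implicit constants
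in $\lesssim$ do not depend on them.

\subsection{Random functionals}

\begin{defn}
A \emph{functional} at level $j$ is a family $F=(F^{m,r})_{m\ge0,r\ge1}$. Here $F^{m,r}(z)$ is
a symmetric random measure on $B^-(z,r)^m$, with values in the $m$-linear maps on $\R^n$. We
require that:
\begin{enumerate}
\item $F^{m,r}(z)$ vanishes for $t\le0$, and depends only on the noise in $B^-(z,r)$;
\item for $t>r^2$ it is, after recentring at $z$, a fixed function of the recentred noise;
\item it is equivariant under $O(n)$ and under $x\mapsto-x$.
\end{enumerate}
We call $m$ the \emph{degree} and $r$ the \emph{label}, and write $F^m$, $F^{\le m}$, etc.\ for
the parts of given degrees. The action on fields is
$F(\phi)(z)=\sum_{m,r}\int F^{m,r}(z;dy)\big(\phi(y_1),\dots,\phi(y_m)\big)$.
\end{defn}

The function in item 2 defines a stationary \emph{bulk version} $\bar F$ on all of space-time.
For the functionals below, it is obtained by omitting every $\one_+$. Letting $t\to\infty$
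shows that it obeys all the bounds that $F$ does. All our kernels are continuous in $z$ for
$t>0$, so the suprema below are measurable.

With $R=R_j$ and $|\cdot|$ the total variation, put
\[
|F|_a(z)=\sum_{m,r}e^{ar}R^{m-1}|F^{m,r}(z)|,\qquad
|F|_\flat(z)=\sum_{m,r}e^{r}2^{-m}R^{m-1}|F^{m,r}(z)|,
\]
\[
\|F\|_q=\sup_z\Big\|\sup_{B(z,1)}|F|_3\Big\|_{L^q},\qquad
\|F\|_{q,\flat}=\sup_z\Big\|\sup_{B(z,1)}|F|_\flat\Big\|_{L^q}.
\]
We regard $\xi_j$ as a functional of degree $0$ and label $1$. By Assumption \ref{a:noise} and
part 2 of Lemma \ref{l:avg}, there is $\Lambda$, an absolute multiple of $\kappa$, such that
\begin{equation}\label{e:xi}
\|\xi_j\|_q\le\tfrac12\Lambda\sqrt q/R_j\qquad(q\ge2n).
\end{equation}

Let $W$ be the symmetric trilinear map with $W(a,a,a)=|a|^2a$. By the symmetries, the means
of $F^0$ and $F^2$ vanish, and there are unique numbers $\mu,Z_\alpha,g$ with the following
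property. The operator $\E\bar F^1$ acts on polynomials of degree at most $2$ as
$\mu+\sum_{|\alpha|=2}Z_\alpha\partial^\alpha$, and $\E\bar F^3$ acts on constants as $gW$. We
write
\[
\Loc F(\phi)=\mu(F)\phi+\sum_{|\alpha|=2}Z_\alpha(F)\partial^\alpha\phi+g(F)|\phi|^2\phi .
\]
For a local expression $P$ of this form, let $U[P](\phi)=\omega*P(\omega*\one_+\phi)$, with
label $1$. We put $\cU=U[W]$.

\subsection{The renormalisation group}

One step consists of three operations.

\emph{Truncation.} For each $z$ and $r$, retract the blocks $(F^{m,r}(z))_{m\le2}$ and
$(F^{m,r}(z))_{m\ge3}$ radially onto the ball of radius $\eta e^{-3r}$ for the norm
$\sum_mR^{m-1}|\cdot|$. The result is a functional $\pi F$ with $|\pi F|_2\le2\eta$. On each
block, $\pi$ is $2$-Lipschitz and does not increase the norm. If $|F|_3(z)\le\eta$, then
$\pi F=F$ at $z$.

\emph{Solving at short scales.} Let $|F|_2\le2\eta$ and $\|\chi\|_\infty\le R/2$. The equation
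$\phi=\chi+\Gamma F(\phi)$ has a unique solution with $\|\phi\|_\infty\le3R/4$, by
contraction. Write
\[
F(\phi)=\widehat F(\chi)=F(\chi)+\cN(F)(\chi).
\]
Iteration expresses $\widehat F$ as a sum over rooted planar trees. Each vertex carries a
kernel $F^{m,r}$, and each of its $m$ slots is either a leaf $\chi$ or is joined through
$\Gamma$ to a child. The label of a tree is the sum of the labels of its vertices, plus $L$
for each edge. After symmetrising, $\cN(F)$ is a functional, namely the sum over trees with at
least two vertices. The sum converges by Lemma \ref{l:tree} below.

\emph{Rescaling.} For $H$ at level $j$, define $\cT H(\phi)=QH(S\phi)$ at level $j-1$, and
replace the label $r$ by $\lceil2r/L\rceil$. This is again a functional, because
$r/L+\frac12\le\lceil2r/L\rceil$. The map $\cT$ multiplies $\mu$ by $L^2$ and preserves $Z$
and $g$.

\begin{defn}
The \emph{flow} started at a finite level $J\le N$ with parameters $\nu\in\R$, $g>0$ is
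\begin{equation}\label{e:flow}
\begin{gathered}
F_J(\phi)=\xi_J+\one_+\Big(\nu\phi+g|\phi|^2\phi+\sum_{k\ge2}\tilde a_kg^k|\phi|^{2k}\phi\Big),\\
F_{j-1}=\cT(F_j+\cN_j),\qquad\cN_j=\cN(\pi F_j).
\end{gathered}
\end{equation}
Here $F_J$ has label $1$. We take $\tilde a_k=a_k(\eps L^N)^{2k-2}$ if $J=N$, and
$\tilde a_k=0$ otherwise. The coefficients of $\Loc F_j$ are denoted by $\mu_j,Z_j,g_j$.
\end{defn}

If $J=N$, $g=\delta^2$ and $\nu=\theta(\eps L^N)^{-2}$, then $\phi=GF_N(\phi)$ is the mild
form of the equation for $u_\eps$, written at level $N$.

\begin{lem}\label{l:exact}
Let $\|\phi_j\|_\infty\le R_j/4$, and define successively
\begin{equation}\label{e:recon}
\phi_i=S\phi_{i-1}+\Gamma\,\pi F_i(\phi_i),\qquad j<i\le J .
\end{equation}
Then $\|\phi_i\|_\infty\le R_i/4$. Suppose that, up to some macroscopic time,
$\pi F_i=F_i$ for $j\le i\le J$ and $\phi_j=G(F_j(\phi_j)+h)$, where $h$ vanishes for $t\le0$.
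Then, up to that time,
\[
\phi_J=G\big(F_J(\phi_J)+(L^{-2}S)^{J-j}h\big).
\]
\end{lem}

\begin{proof}
The bound follows from \eqref{e:split} and $|\pi F_i(\phi)|\le2\eta R_i$. All operations are
causal, and in the absence of truncation $F_{i-1}(\phi_{i-1})=QF_i(\phi_i)$. Now use
\eqref{e:split} and $SG=GL^{-2}S$ inductively.
\end{proof}

The next lemma says that $\cT$ contracts everything except the local terms and the noise.

\begin{lem}\label{l:lin}
Let $H$ be a functional at level $j+k$, with $j\ge0$ and $k\ge1$, and let $M=L^k$. Use the
same $R$ on both sides of the following bounds, and let $q\ge2n$.
\begin{enumerate}
\item $\|\cT^kH^{\ge4}\|_q\lesssim M^{-1}\|H^{\ge4}\|_{q,\flat}$.
\item Let $m\le3$, $s\in\{1,2\}$, and $\|H^m\|_{p,\flat}\le ap^{s/2}$ for $2n\le p\le q$. Then
\begin{multline*}
\big\|\cT^kH^m-U[\Loc\cT^kH^m]\big\|_q\lesssim aM^{-1}q^{s/2}\\
+aM^{3-m}\min\big\{q^{s/2},\ M^{-3}n^{s/2}\sqrt q+(s-1)M^{-6}q\big\}.
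\end{multline*}
The second term is absent if $H^m$ is deterministic.
\item $\|Q^kH^0\|_q\lesssim\sqrt q\,\|H^0\|_{2,\flat}+qM^{-3/2}\|H^0\|_{q,\flat}$, where $Q$
acts on labels as $\cT$ does.
\end{enumerate}
For fixed $q$, the bound in part 2 is thus $O(M^{-1})\|H^m\|_{q,\flat}$ if $m\ge1$, and
$O(1)\|H^0\|_{q,\flat}$ if $m=0$.
\end{lem}

\begin{proof}
The image of $H^{m,r}$ has label $\lceil r(2/L)^k\rceil$. Its density at $z$, in the variables
$w_1,\dots,w_m$, is
\[
M^{3-m}\int M^{-6}\rho^{(k)}(z-y/M)\int H^{m,r}(y;dy_1\dots dy_m)
\prod_{b=1}^m\rho^{(k)}(y_b/M-w_b)\one_+(w_b)\,dy .
\]
Absolute values and Minkowski's inequality give part 1, since
$M^{3-m}(L/2)^m\lesssim M^{-1}2^{-m}$ for $m\ge4$. They also show that the labels
$r>(L/2)^k$ contribute $\lesssim M^{-2}\|H^m\|_{q,\flat}$, both to $\cT^kH^m$ and to its local
part, thanks to the weight $e^r$. All other labels are sent to $1$. For these, the same weight
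absorbs every power of $r$ below.

Expand the product of the $\rho^{(k)}$ in the variables $y_b-y$, up to degree $3-m$. The
remainder is $\lesssim(r/M)^{4-m}$ and contributes $aM^{-1}q^{s/2}$. A term of degree
$|\alpha|$ is $M^{3-m-|\alpha|}$ times an average, at scale $M$, of
\[
X(y)=\frac1{\alpha!}\int H^{m,r}(y;dy_1\dots dy_m)\,(y_1-y,\dots,y_m-y)^\alpha
\]
against a test function that depends smoothly on $z$ and on $w\in\{t>0\}^m$. Let $\bar x$ be
the bulk mean of $X$, and write $X=(X-\E X)+(\E X-\bar x)+\bar x$.

For the first piece use either Minkowski's inequality or part 1 of Lemma \ref{l:avg}, and
integrate over $w$. This gives the minimum in the statement. The other two pieces vanish
unless $m\in\{1,3\}$. The second piece is supported in $t\le r^2$. The test function vanishes
for $t\le0$ and is $\lesssim t/M^2$ for $t>0$, because it contains a factor
$\partial^\alpha\rho^{(k)}(y/M-w_b)\one_+(w_b)$. So this piece contributes
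$\lesssim M^2(r/M)^4aq^{s/2}$. The third piece gives $U[\Loc\cT^kH^m]$ with $\rho^{(k)}$ in
place of $\omega$. The replacement costs a factor $M^2M^{-3}$.

Part 3 is proved in the same way, from part 3 of Lemma \ref{l:avg}.
\end{proof}

For the trees we use the local size $\loc H(z)=\sup_ye^{-|y-z|/5}|H|_2(y)$. Summing over unit
cells gives $\|\loc H(z)\|_{L^q}\lesssim\|H\|_q$.

\begin{lem}\label{l:tree}
Let $|F|_2,|F'|_2\le2\eta$, and let $H_1,\dots,H_p$ be functionals, $0\le p\le5$. Consider all
trees with at least two vertices in which $p$ distinct marked vertices carry $H_1,\dots,H_p$,
and each other vertex carries $F$ or $F'$. The sum of their norms $|\cdot|_\flat(z)$ is
\[
\lesssim\eta^{2-p}\prod_{b=1}^p\loc{H_b}(z).
\]
\end{lem}

\begin{proof}
Replace all kernels by their variation measures. Give a vertex at $y$ the sum of the measures
of $F$, of $F'$, and of the $\eta e^{-|y-z|/5}H_b/\loc{H_b}(z)$. This sum has
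$|\cdot|_2\le9\eta$. Let $f_m(y)$ be its part of degree $m$ in that norm. Let $\Sigma_h$ be the
supremum, over the position of the root, of the sum over trees of height at most $h$, with
weight $e^{2r}2^{-m}R^{m-1}$. With $A=e^{2L}\|\Gamma\|_{L^1}$,
\[
\Sigma_{h+1}\le\sup_y\sum_mf_m(y)\big(\tfrac12+A\Sigma_h\big)^m .
\]
If $9A\eta\le\frac14$, then $\Sigma_h\le9\eta$ for all $h$. The trees with at least two
vertices contribute at most
$\sup_y\sum_mf_m(y)\big((\frac12+9A\eta)^m-2^{-m}\big)\lesssim\eta^2$. In a tree of label $r$
rooted at $z$, all vertices lie in $B(z,r)$. So removing the factors $e^{-|y-z|/5}$ from the
marked vertices costs at most $e^r$.
\end{proof}

\section{Bounds on the renormalised functionals}\label{s:bounds}

We estimate a flow and the difference of two flows at the same time. Let $F$ and $F'$ be flows
with the same noise, started at levels $J\le J'$. Objects above the starting level of their
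flow are set to zero. Given $D\ge4\gamma_J^{1/10}$, put
\[
d_j=\min\{2,D\gamma_j^{-1/10}\}.
\]
\emph{In this section, the norm of an object $X$ at level $j$ means}
\begin{equation}\label{e:pair}
\max\{\|X\|,\ \|X'\|,\ \|X-X'\|/d_j\}.
\end{equation}
This convention is compatible with linear maps, and up to constants with products and with
$\pi$. When $d_j=2$, it is just the larger of the two norms. A single flow is the case $F'=F$,
$D=\infty$. Each statement is proved first in that case, and is then available for a pair
at all levels with $d_j=2$.

We use the following facts without comment. The ratios $\gamma_j/\gamma_{j+k}$ and
$d_{j+k}/d_j$ lie in $[1,1+k]$, so they are harmless in geometric sums. Also
$d_i\gamma_i^{1/10}$ is non-increasing, so that
\[
\sum_{i>j}d_i\gamma_i^{1+a}=O(d_j\gamma_j^a)\qquad(a>\tfrac1{10}).
\]
Let $T_i=\lceil\log_L(1/\gamma_i)\rceil$. Over $5T_i$ levels, $\gamma_i$ and $d_i$ change by a
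factor at most $2$. We call a level $i$ \emph{late} for a flow if $i+5T_i$ is at most its
starting level, and \emph{early} otherwise. If $d_i<2$, then $i$ is late for both flows.

Define $s_J=g_J$ and $s_{j-1}=s_j+\beta g_j^2$. We consider the conditions
\begin{equation}\label{e:cond}
\begin{gathered}
|\mu_i|\le\gamma_i^{3/4},\qquad|\gamma_i/s_i-1|\le\tfrac12\qquad\text{for each flow},\\
|\mu_i-\mu_i'|\le d_i\gamma_i^{3/4},\qquad|s_i-s_i'|\le d_i\gamma_i\qquad\text{if }i\le J .
\end{gathered}
\end{equation}
The second line follows from the first when $d_i=2$. Let $q_j$ be the largest even integer not
exceeding $(\eta R_j/8\Lambda)^2$. It increases with $j$.

We write $X=O(\gamma_i^a)$ if the $L^q$ norm of $X$, in the sense of \eqref{e:pair}, is
$O(\gamma_i^a)$ for each fixed $q$. Only finitely many values of $q$ are used. In this
notation, kernels of degree at most $3$ are measured with $R=1$. We use $\|\cdot\|_q$ for
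$F_i$ and for images under $\cT$, and $\|\cdot\|_{q,\flat}$ for trees built from them. A field
$\phi$ is measured by $\sup_z\|\sup_{B(z,1)}|\phi|\|_{L^q}$.

\begin{thm}\label{t:bounds}
Let $n\ge\kappa^4$. If \eqref{e:cond} holds at all levels $i\ge j$, then
\begin{equation}\label{e:B}
\|F_j^{\le2}\|_q\le\Lambda\sqrt q/R_j\quad(2n\le q\le q_j),\qquad
\|F_j^{\ge3}\|_{q_j}\le\eta/8,
\end{equation}
and
\begin{equation}\label{e:marg}
Z_j=O(\gamma_j),\qquad g_j-s_j=O(\gamma_j^{6/5}),\qquad
\Theta_j:=F_j^0-\xi_j=O(\gamma_j^{1/5}).
\end{equation}
\end{thm}

The proof is by downward induction. Until the end of the section we assume that, at all levels
$i>j$,
\begin{equation}\label{e:ind}
\eqref{e:B}\text{ holds},\qquad|Z_i|\le\gamma_i^{3/4},\qquad|g_i|\le3\gamma_i .
\end{equation}
All constants in $O(\cdot)$ are derived from \eqref{e:cond} and \eqref{e:ind} alone, so they do
not grow during the induction.

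Below the starting level, \eqref{e:flow} gives
\begin{equation}\label{e:duh}
F_i=\xi_i+\Theta_i+U[\Loc F_i]+\cE_i,\qquad\Theta_i=\sum_{k\ge1}Q^k\cN^0_{i+k}.
\end{equation}
Here $\cE_i$ is the sum of the errors $\cT^kH-U[\Loc\cT^kH]$, over $H=\cN^{\ge1}_{i+k}$,
$k\ge1$, and over $H=F_J^{\ge1}$, $k=J-i$. The last error is deterministic. By Lemma
\ref{l:lin}, its parts of degree $1$, $3$ and $\ge4$ have norms $\lesssim L^{-(J-i)}$ times
\begin{equation}\label{e:init}
\gamma_J^{3/4},\qquad c_1\eta,\qquad\kappa\eta^2 .
\end{equation}

\subsection{Bounds on the nonlinear terms}

\begin{lem}\label{l:N}
For $i>j$ and $2n\le q\le q_i$,
\[
\|\cN_i\|_{q,\flat}\lesssim\eta^2,\qquad
\|\cN_i^2+\cN_i^3\|_{q,\flat}\lesssim\eta\Lambda\sqrt q/R_i,\qquad
\|\cN_i^{\le1}\|_{q,\flat}\lesssim\Lambda^2q/R_i^2 .
\]
\end{lem}

\begin{proof}
If a tree has $n_p$ vertices of degree $p$, its degree is
\begin{equation}\label{e:count}
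m=1+\sum_p(p-1)n_p .
\end{equation}
Call a vertex low if $p\le2$. A tree with at least two vertices contains a low vertex if
$m\le3$, and two low vertices if $m\le1$. Put
\[
X=\loc{(\pi F_i)^{\le2}}+\loc{(\pi F'_i)^{\le2}}\lesssim\eta .
\]
Lemma \ref{l:tree} bounds the three quantities for each flow by $\eta^2$, $\eta X$ and $X^2$.

The difference of two trees telescopes into trees in which one vertex carries
$\pi F_i-\pi F_i'$. Let $X_*$ and $Y_*$ be the local sizes of the low and high parts of this
difference, divided by $d_i$. The three differences, divided by $d_i$, are then bounded by
\[
\eta(X_*+Y_*),\qquad\eta X_*+XY_*,\qquad XX_*+\eta^{-1}X^2Y_* .
\]
For any random variable $Y$,
\[
\|XY\|_{L^q}\lesssim\Lambda\sqrt q\,R_i^{-1}\|Y\|_{L^{2q\wedge q_i}} .
\]
If $2q\le q_i$, this is Cauchy--Schwarz. Otherwise it follows from
$X\lesssim\eta\lesssim\Lambda\sqrt q/R_i$. Together with \eqref{e:B}, this proves the lemma.
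\end{proof}

By \eqref{e:B}, $\|F_i\|_{q_i}\le\eta/4$. Markov's inequality gives
\begin{equation}\label{e:rare}
\P\Big(\sup_{B(z,1)}|F_i|_3>\eta\Big)\le4^{-q_i}.
\end{equation}
Since $q_i$ is of order $1/\gamma_i$, H\"older's inequality yields
$\|\pi F_i-F_i\|_q=O(\gamma_i^{10})$ for fixed $q$. We may therefore ignore $\pi$ in estimates
of fixed moments.

\begin{lem}\label{l:fixed}
Let $i>j$, $\gamma=\gamma_i$ and $\psi_i=\Gamma F_i^0$.
\begin{enumerate}
\item $F_i^0=O(1)$ and $F_i^1=O(\gamma^{3/4})$, while $F_i^1-\E F_i^1$, $F_i^2$ and $F_i^3$ are
$O(\gamma)$.
\item Up to errors $O(\gamma^{3/2})$,
\begin{gather*}
\cN_i^0=F_i^1\psi_i+F_i^2(\psi_i,\psi_i)+F_i^3(\psi_i,\psi_i,\psi_i),\\
\cN_i^1=2F_i^2(\psi_i,\cdot)+3F_i^3(\psi_i,\psi_i,\cdot),\qquad
\cN_i^2=3F_i^3(\psi_i,\cdot,\cdot),\qquad\cN_i^3=0 .
\end{gather*}
In particular $\cN_i^0=O(\gamma^{3/4})$ and $g_{i-1}-g_i=O(\gamma^{3/2})$.
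\item If $i$ is late and $T=T_i$, then up to errors $O(\gamma^{3/2})$,
\[
F_l^3=g_l\,\cU\quad(i\le l\le i+2T),\qquad
F_l^2=3\sum_{k=1}^Tg_{l+k}\cT^k\cU(\psi_{l+k},\cdot,\cdot)\quad(i\le l\le i+T).
\]
\end{enumerate}
\end{lem}

\begin{proof}
The bounds on $F^0,F^2,F^3$ are contained in \eqref{e:B}. Lemma \ref{l:N} gives
$\cN^1=O(\gamma)$. The bounds on $F^1$ then follow from \eqref{e:duh}, \eqref{e:init} and Lemma
\ref{l:lin}.

The trees displayed in part 2 are those with exactly one vertex of positive degree, that
degree being at most $3$. Every other tree satisfies
$\frac32n_1+2n_2+\sum_{p\ge3}(p-1)n_p\ge3$. By \eqref{e:count}, this means
\[
n_0+\tfrac32n_1+n_2\ge4-m .
\]
In the norm with $R=R_i$, vertices of degree $0$, $1$ and $2$ have sizes $O(R^{-1})$,
$O(R^{-3/2})$ and $O(R^{-1})$. Mark at most four of them, and one more vertex for a difference.
Lemma \ref{l:tree} bounds the sum of these trees by $O(R^{m-4})$. In the norm with $R=1$, this
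is $O(R^{-3})=O(\gamma^{3/2})$.

Part 3 follows by inserting part 2 into \eqref{e:duh} and using Lemma \ref{l:lin}. The initial
error and the terms with $k>T$ are negligible, as $L^{-T}\le\gamma$.
\end{proof}

\subsection{The effective noise}

The terms in the sum \eqref{e:duh} for $\Theta_i$ do not decay geometrically, and their norms
are not summable. They are, however, almost orthogonal.

\begin{lem}\label{l:theta}
For $i\ge j$ we have $\Theta_i=O(\gamma_i^{1/5})$. Moreover
$\|\Theta_j\|_q\lesssim\eta\Lambda\sqrt q/R_j$ for $2n\le q\le q_j$.
\end{lem}

\begin{proof}
For functionals $X,Y$ of degree $0$ at one level, put
\[
(X,Y)=\int\E\,\bar X(0)\cdot\bar Y(y)\,dy,\qquad[X]=(X,X)^{1/2},
\]
the integral being over time and the torus. This form is symmetric, non-negative and invariant
under $Q$. Parts with labels $r,r'$ are independent at distance $r+r'+1$. Hence
$|(X,Y)|\lesssim\|X\|_{2,\flat}\|Y\|_{2,\flat}$, with $R=1$.

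\emph{Step 1.} Let $i>j$ be late, and write $\gamma=\gamma_i$, $T=T_i$, $I=i+3T$. We claim that
\begin{equation}\label{e:orth}
|(\Theta_i,\cN_i^0)|=O(\gamma^{7/5}),\qquad
|(\Theta_i-\Theta_i',\cN_i^0-\cN_i'^0)|=O(d_i^2\gamma^{7/5}).
\end{equation}
We work in the bulk. By Lemmas \ref{l:lin} and \ref{l:fixed},
$F_l^0=Q^{I-l}F_I^0+O(T\gamma^{3/4})$ for $i\le l\le I$, and the same holds for $\Theta_l$.
We may therefore replace $\psi_l$ by $\tilde\psi_l=\Gamma Q^{I-l}F_I^0$ in Lemma \ref{l:fixed}.
We also have
\[
F_i^1=\E F_i^1+\sum_{k=1}^T\cT^k(\cN^1_{i+k}-\E\cN^1_{i+k})+O(\gamma^{3/2}).
\]
Substitute the expressions of Lemma \ref{l:fixed} into one another. By Lemma \ref{l:lin}, the
errors are not amplified by the maps $\cT^k$. We obtain
\[
\cN_i^0=Y+O(T\gamma^{3/2}),
\]
where $Y(0)$ is an integral of products of one or three values of the $\tilde\psi_l$,
$i\le l\le i+2T$, against deterministic measures. These measures have total mass $O(L^{3T})$,
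since $\cT^k$ costs at most a constant times $L^{2k}$ in degree $1$ and $L^k$ in degree $2$.
It remains to bound, for $X=\Theta_I=O(1)$,
\[
(Q^{3T}X,Y)=L^{-9T}\int\E\,Y(0)\cdot X(y)\,dy .
\]
With $M=L^{I-l}\in[L^T,L^{3T}]$,
\[
\tilde\psi_l(w)=M^{-3}\int f(w-y/M)F_I^0(y)\,dy,\qquad f=\Gamma*\rho^{(I-l)} .
\]
The function $f$ is bounded, has bounded support and integrates to zero. So by stationarity,
$\int\E\,\tilde\psi_l(w)\otimes X(y)\,dy=0$. This disposes of the linear part of $Y$ and of all
pairings in the cubic part. What remains is a fourth cumulant of $F_I^0,F_I^0,F_I^0,X$. For
given labels, it vanishes unless the four points have diameter at most a constant times the sum
of the labels. Its absolute integral over three of the points is therefore $O(1)$. Each cubic
term thus contributes $O(M_1^3M_2^{-3}M_3^{-3})=O(L^{3T})$, and
\[
(Q^{3T}X,Y)=O(L^{-9T}L^{3T}L^{3T})=O(\gamma^3).
\]
For the differences, take $X=\Theta_I-\Theta_I'$, and telescope $Y-Y'$ so that either the
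measure or one factor $\tilde\psi$ is a difference. This gains $d_i^2$ and proves
\eqref{e:orth}.

\emph{Step 2.} We have $\Theta_{i-1}=Q(\Theta_i+\cN_i^0)$. At early levels, the triangle
inequality gives $[\Theta_i]=O(T_i\gamma_i^{3/4})$. At late levels, \eqref{e:orth} gives
\[
[\Theta_{i-1}]^2\le[\Theta_i]^2+O(\gamma_i^{7/5}).
\]
Hence $[\Theta_i]=O(\gamma_i^{1/5})$ for each flow. For the difference, start the same
recursion at the highest level with $d_i<2$. There $d_i\ge1$, so the single-flow bound
suffices. Since $d_i^2\gamma_i^{1/5}$ is non-increasing, we get
$[\Theta_i-\Theta_i']=O(d_i\gamma_i^{1/5})$.

\emph{Step 3.} For $X$ of degree $0$ and $M=L^k$, with $R=1$,
\begin{equation}\label{e:var}
\|Q^kX\|_2=O\big([X]+M^{-1/2}\|X\|_{2,\flat}\big).
\end{equation}
Indeed, large labels are negligible as in Lemma \ref{l:lin}. For a smooth $f$ on the torus,
the variance of $M^{-3}\int f(y/M)X(y)\,dy$ is a double integral against the covariance. In it,
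replace $f(y'/M)$ by $f(y/M)$, and then $\int\E X(y)\cdot X(y')\,dy'$ by $\one_+(y)[X]^2$. The
contribution of labels $r,r'$ has range $r+r'+1$, and is stationary outside a time layer of
thickness $\lesssim(r+r')^2$. So both errors are $O(M^{-1}\|X\|_{2,\flat}^2)$.

Now write, with $T=T_i$,
\begin{equation}\label{e:window}
\Theta_i=Q^T\Theta_{i+T}+\sum_{k=1}^TQ^k\cN^0_{i+k}.
\end{equation}
The sum is $O(T\gamma_i^{3/4})$. By \eqref{e:var} and Step 2,
$\|\Theta_i\|_2=O(\gamma_i^{1/5})$ for all $i\ge j$. Using this at level $i+T$, part 3 of Lemma
\ref{l:lin} gives, still with $R=1$ and for $q\le q_i$,
\[
\|Q^T\Theta_{i+T}\|_q\le O(\gamma_i^{1/5})\sqrt q+O(q\gamma_i^{3/2})\sqrt q
=O(\gamma_i^{1/5})\sqrt q ,
\]
with constants independent of $q$. This proves the first claim. For the second, apply Lemma
\ref{l:N} and part 2 of Lemma \ref{l:lin}, with $s=2$, to the sum in \eqref{e:window}. With
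$R=1$ it is
\[
\lesssim\Lambda^2R_j^{-1}(q+Tn\sqrt q)\lesssim\eta\Lambda\sqrt q ,
\]
because $\Lambda\sqrt q\le\eta R_j$ and $\lambda$ is small.
\end{proof}

\subsection{Values of the running constants}

\begin{lem}\label{l:back}
If $\|\phi_j\|_\infty\le R_j/4$ and $\phi_j=O(1)$, then the fields \eqref{e:recon} satisfy
$\phi_i=O(1)$ and $\pi F_i(\phi_i)=\xi_i+O(\gamma_i^{1/5})$ for $i>j$.
\end{lem}

\begin{proof}
Since $\|\phi_i\|_\infty\le R_i/4$,
\[
|\pi F_i(\phi_i)-(\pi F_i)^0|(z)\lesssim\eta\sum_re^{-3r}\sup_{B(z,r)}|\phi_i| .
\]
So the $L^q$ norm of $\phi_i$ is at most half that of $\phi_{i-1}$, plus $O(1)$, plus
$C\eta$ times itself. Thus $\phi_i=O(1)$. The same recursion applies to $\phi_i-\phi_i'$, with
the source $(\pi F_i-\pi F_i')(\phi_i)$, which is $O(d_i)$ by H\"older's inequality. The
degrees $1$ to $3$ contribute $O(\gamma_i^{3/4})$ to $\pi F_i(\phi_i)$, and the higher ones
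$O(R_i^{-3})$. Lemma \ref{l:theta} completes the proof.
\end{proof}

\begin{prop}\label{p:beta}
$Z_j=O(\gamma_j)$ and $g_j-s_j=O(\gamma_j^{6/5})$.
\end{prop}

\begin{proof}
We work in the bulk and take $\phi_j=0$ in \eqref{e:recon}. Let $A_i,B_i,C_i$ be the first
three derivatives of $\pi F_i$ at $\phi_i$. For $i=j$, use $F_j$ in place of $\pi F_j$. These
are stationary random kernels with exponential decay. The degrees $\ge4$ contribute
$O(\gamma_i^{3/2})$ to each of them. So for $i>j$, writing $\gamma=\gamma_i$, Lemmas
\ref{l:fixed} and \ref{l:back} give
\begin{gather*}
A_i=O(\gamma^{3/4}),\qquad A_i-\E A_i=O(\gamma),\qquad C_i=O(\gamma),\\
B_i=2F_i^2+6F_i^3(\phi_i,\cdot,\cdot)+O(\gamma^{3/2})=O(\gamma).
\end{gather*}
If $i$ is late, then also $C_i-\E C_i=O(\gamma^{3/2})$.

\emph{Step 1: the chain rule.} Differentiate $\phi=\chi+\Gamma\pi F_i(\phi)$ at
$\chi=S\phi_{i-1}$, and drop the index $i$. With $P=(1-\Gamma A)^{-1}$, the first and third
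derivatives of $\widehat{\pi F_i}$ in a direction $a$ are
\[
APa,\qquad(1-A\Gamma)^{-1}\big[C(Pa,Pa,Pa)+3B\big(Pa,P\Gamma B(Pa,Pa)\big)\big].
\]
The resolvents have deterministically bounded kernels, as $|A|\lesssim\eta$. Up to
$O(\gamma^{9/4})$, these derivatives are therefore
\begin{gather*}
(A+A\Gamma A)a,\\
C(a,a,a)+3B(a,\Gamma B(a,a))+A\Gamma C(a,a,a)+3C(\Gamma Aa,a,a).
\end{gather*}
Their images under $\cT$ are $A_{i-1}$ and $C_{i-1}$, up to negligible truncation errors.

The operator $(\E A)\Gamma(\E A)$ annihilates polynomials of degree at most $2$, and
$\E[A\Gamma A]$ differs from it by $O(\gamma^2)$. Hence
$Z(A_{i-1})=Z(A_i)+O(\gamma_i^2)$. At the starting level $A$ is a multiplication operator, so
$Z(A_J)=0$. Summing gives $Z_j=Z(A_j)=O(\gamma_j)$.

Next let $a$ be constant. Then $\Gamma(\E A)a=0$ and $\Gamma(\E C)(a,a,a)=0$. So the last two
terms of the third derivative have mean $O(\gamma^{9/4})$ at late levels, and $O(\gamma^{7/4})$
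at early ones. With $\hat g_i=g(C_i)/6$, at late levels we get
\begin{equation}\label{e:ghat}
(\hat g_{i-1}-\hat g_i)|a|^2a=\tfrac12\E B_i\big(a,\Gamma B_i(a,a)\big)+O(\gamma_i^{9/4}).
\end{equation}
At early levels the increment is $O(\gamma_i^{7/4})$. Moreover $\hat g_j=g_j$ and
$\hat g_J=g_J+O(\gamma_J^{3/2})$.

\emph{Step 2: the one-loop term.} Let $i$ be late and $T=T_i$. By Lemma \ref{l:back},
\[
\phi_i=\sum_{k=0}^{i-j-1}S^k\Gamma\xi_{i-k}+O(\gamma^{1/5}).
\]
In part 3 of Lemma \ref{l:fixed}, replace $\psi_{i+k}$ by $\Gamma\xi_{i+k}$ and $g_{i+k}$ by
$g_i$. Lemma \ref{l:lin} sums the resulting errors. Using
$\rho^{(k)}*\omega_{L^{-k}}=\omega$, we find
\begin{gather*}
B_i(a,b)=6g_i\,\omega*W(\Psi,\omega*a,\omega*b)+O(\gamma^{6/5}),\\
\Psi=\sum_{j<l\le i+T}L^{l-i}(\omega*\Gamma*\xi_l)(L^{l-i}\cdot).
\end{gather*}
The covariance of $\Psi$ is a multiple of the identity. For a standard Gaussian vector $X$,
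the formula $3W(x,y,z)=(x\cdot y)z+(x\cdot z)y+(y\cdot z)x$ gives
\[
\E\,W\big(X,a,W(X,a,a)\big)=\tfrac{n+8}9|a|^2a .
\]
So \eqref{e:ghat} becomes
\begin{equation}\label{e:bi}
\begin{gathered}
\hat g_{i-1}-\hat g_i=2(n+8)b_ig_i^2+O(\gamma_i^{11/5}),\\
b_i=\int H(y)\,\E\Psi_1(0)\Psi_1(-y)\,dy,\qquad H=\omega*\Gamma*\omega .
\end{gathered}
\end{equation}
The number $b_i$ is the same for both flows.

\emph{Step 3: evaluation of $b_i$.} The $l$-th term of $\Psi$ is the noise, written at level
$i$, convolved with $M^2(\omega*\Gamma*\rho^{(N-l)})_M$, where $M=L^{i-l}$. Estimate the widest
of the three kernels involved in $L^\infty$ and the others in $L^1$. A pair of scales $M,M'$
then contributes
\[
O\big(M^2M'^2\max\{1,M,M'\}^{-6}\big)
\]
to $b_i$, which is summable over all powers of $L$. Replacing $\rho^{(N-l)}$ by $\omega$, and
the covariance of the noise by $\delta_0$, multiplies this bound by $O(L^{-T})$ in the error.
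Adding the missing scales and removing the periodicity costs $O(L^{-T}+L^{-(i-j)})$.

Put $\tilde G=G*\omega*\omega$. This function is bounded, and equals $G$ outside a compact set.
We have $H=\tilde G-L^2\tilde G_L$, so $\sum_{M\in L^{\mathbf Z}}M^2H_M=G$. It follows that
\[
b_i=\int H\,C_*+O(\gamma_i+L^{-(i-j)}),\qquad C_*(t,x)=\frac12\int_{|t|}^\infty G(s,x)\,ds ,
\]
where $C_*$ is the covariance of $G*\xi$. It is homogeneous of degree $-2$, and
$\int G(t,x)C_*(t,x)\,dx=(64\pi^2t)^{-1}$. Hence, for any large $t_0$,
\[
\int H\,C_*=\int_{t_0/L^2}^{t_0}\frac{dt}{64\pi^2t}=\frac{\log L}{32\pi^2}=\frac\beta{2(n+8)} .
\]
Summing \eqref{e:bi} over the late levels, and adding the $O(T_J)$ early ones, gives
$g_j=g_J+\beta\sum_{i>j}g_i^2+O(\gamma_j^{6/5})$. This is the second claim.
\end{proof}

\subsection{Proof of Theorem \ref{t:bounds}}\label{s:close}

The bounds \eqref{e:marg} are Lemma \ref{l:theta} and Proposition \ref{p:beta}. For small
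$\lambda$ they imply the last two inequalities of \eqref{e:ind} at level $j$.

It remains to prove \eqref{e:B}. At the starting level it follows directly from \eqref{e:xi}
and the bounds \eqref{e:init}, which hold for $F_J$ itself. Otherwise we use \eqref{e:duh},
with Lemma \ref{l:N} inserted into Lemma \ref{l:lin}. Passing from $R_{j+k}$ to the smaller
$R_j$ does not increase norms in degrees $\ge1$. Let $2n\le q\le q_j$.

In degree $1$ take $s=2$. The $k$-th error is $\lesssim\Lambda^2R_j^{-2}M^{-1}(q+n\sqrt q)$,
up to the factor $1+k$. Their sum is $\lesssim\eta\Lambda\sqrt q/R_j$. The local and initial
terms are $O(\gamma_j^{3/4})$, which is smaller.

In degrees $2$ and $3$ take $s=1$, and use
\[
M\min\{1,M^{-3}n^{1/2}\}\le n^{1/4}M^{-1/2}.
\]
The errors sum to $\lesssim n^{1/4}\eta\Lambda\sqrt q/R_j$. The local and initial cubic terms
are $\lesssim c_1\eta$.

In degrees $\ge4$ the total is $\lesssim\kappa\eta^2$.

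Together with \eqref{e:xi} and Lemma \ref{l:theta}, and since $\kappa\eta\le n^{1/4}\eta=c_2$,
this yields
\[
\|F_j^{\le2}\|_q\le(\tfrac12+Cc_2)\Lambda\sqrt q/R_j,\qquad
\|F_j^{\ge3}\|_{q_j}\le C(c_1+c_2)\eta ,
\]
with $C$ absolute. We fix $c_1,c_2$ so small that \eqref{e:B} follows. \qed

\section{Convergence to the limit}\label{s:limit}

Norms now have their ordinary meaning again, unless we say otherwise.

\subsection{Choice of the parameters}

Call a flow \emph{tuned} if the first line of \eqref{e:cond} holds at all levels, and
$\mu_0=0$, $s_0=\lambda$. Whenever Theorem \ref{t:bounds} applies at a level $j\ge1$, it gives,
together with Lemma \ref{l:N},
\begin{equation}\label{e:rec}
\mu_{j-1}=L^2\big(\mu_j+O(\gamma_j)\big),\qquad
\frac1{s_{j-1}}-\frac1{\gamma_{j-1}}=\frac1{s_j}-\frac1{\gamma_j}+O(\gamma_j^{1/5}).
\end{equation}
For a pair of flows and $j\le J$, these error bounds hold in the sense of \eqref{e:pair}.

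\begin{lem}\label{l:tune}
For every starting level $J$ there is a tuned flow. Every tuned flow satisfies
$\mu_j=O(\gamma_j)$ and $s_j^{-1}=\gamma_j^{-1}+O(\gamma_j^{-4/5})$.
\end{lem}

\begin{proof}
The coefficients of $\Loc\cN_j$ are means of bounded variables. By Lemma \ref{l:tree}, these
variables are continuous in $(\nu,g)$. So
\[
y_j=\big(\mu_j\gamma_j^{-3/4},\ 2(\gamma_j/s_j-1)\big)
\]
is a continuous function of $(\nu,g)$. Let $\Omega_j$ be the open set on which
$y_i\in(-1,1)^2$ for all $i\ge j$. Theorem \ref{t:bounds} applies on its closure. By
\eqref{e:rec} and $\gamma_j^{-1}=\gamma_{j-1}^{-1}+\beta$, if a coordinate of $y_j$ equals
$\pm1$ there, then the same coordinate of $y_{j-1}$ has the same sign and modulus larger
than $1$.

It follows that $y_j$ maps $\partial\Omega_j$ into the boundary of the square. It also follows
that the linear homotopy from $y_j$ to $y_{j-1}$ has no zero on $\partial\Omega_j$. All zeros
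of $y_{j-1}$ in $\Omega_j$ lie in $\Omega_{j-1}$. So the Brouwer degree of $y_j$ on $\Omega_j$
at $0$ does not depend on $j$. It is $\pm1$ for $j=J$, and hence $y_0$ has a zero in
$\Omega_0$. The estimates follow by solving \eqref{e:rec} upwards from level $0$.
\end{proof}

\begin{prop}\label{p:stab}
Let $F,F'$ be tuned flows with the same noise, started at levels $J\le J'$. Then
\[
\|F_j-F_j'\|_{q_j}\le\eta\,(\gamma_J/\gamma_j)^{1/10}\qquad(j\le J).
\]
\end{prop}

\begin{proof}
Put
\[
D_*=\max_{j\le J}\gamma_j^{1/10}\max\big\{\gamma_j^{-3/4}|\mu_j-\mu_j'|,\
\gamma_j^{-1}|s_j-s_j'|\big\},\qquad D=\max\{D_*,4\gamma_J^{1/10}\}.
\]
With this $D$, the conditions \eqref{e:cond} hold at all levels. Solving the difference of the
recursions \eqref{e:rec} upwards from level $0$ gives
\[
|\mu_j-\mu_j'|=O(d_j\gamma_j),\qquad
|s_j^{-1}-s_j'^{-1}|=O\Big(d_j\sum_{i\le j}\gamma_i^{1/5}\Big)=O(d_j\gamma_j^{-4/5}).
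\]
Thus $|s_j-s_j'|=O(d_j\gamma_j^{6/5})$, and $D_*=O(\lambda^{1/5})D\le D/2$. This forces
$D=4\gamma_J^{1/10}$, and \eqref{e:B} gives the claim.
\end{proof}

\subsection{The limiting process}

Let $\alpha\in(-2,-1)$, and let $\|u\|_\alpha$ be the supremum of $M^{-\alpha}|f_M*u|(t,x)$
over $t\le1$, $x\in\T^4$, $M\le1$, and $f$ supported in $\{t\ge0,|z|\le1\}$ with
$\|f\|_{C^2}\le1$. The space $\cC^\alpha$ is the completion, for this norm, of the continuous
functions that vanish for $t\le0$.

Take a tuned flow started at level $J$. For times $t\le1$, the equation
$\phi_0=G\pi F_0(\phi_0)$ has a unique solution with $\|\phi_0\|_\infty\le R_0/4$, by
contraction. Define $\phi_i$ by \eqref{e:recon} for times up to $L^{2i}$, and let
\begin{equation}\label{e:series}
\Phi[F]=L^J\phi_J(L^J\cdot)=\rho^{(J)}*\phi_0
+\sum_{i=1}^JL^i\big(\rho^{(J-i)}*\Gamma*\pi F_i(\phi_i)\big)(L^i\cdot).
\end{equation}
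We have $|\pi F_i(\phi_i)|\le R_i$, and $\Gamma$ annihilates affine functions. So the $i$-th
term, tested at scale $M$, is $\lesssim L^iR_i\min\{1,(L^iM)^{-2}\}$. Its norm in $\cC^\alpha$
is thus $\lesssim L^{(1+\alpha)i}R_i$. This bound is deterministic and summable.

For fixed $i$, the field $\phi_i$ is a Lipschitz function of $F_0,\dots,F_i$, in the supremum
norms up to macroscopic time $1$. Proposition \ref{p:stab} therefore gives, for tuned flows
with the same noise started at $J\le J'$,
\begin{equation}\label{e:cauchy}
\E\|\Phi[F]-\Phi[F']\|_\alpha\le e_J,\qquad e_J\to0\quad(J\to\infty),
\end{equation}
where $e_J$ does not depend on $J'$, $N$, $V$ or the noise.

Apply this with $N=\infty$. The fields $\Phi[F]$ of tuned white noise flows converge in $L^1$
as $J\to\infty$, to a limit that does not depend on the choice of tuned parameters. \emph{This
limit is $\Phi^\lambda$.}

Let $\tau[F]$ be the infimum of the macroscopic times at which $|F_j|_3>\eta$ somewhere, for
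some $j$, capped at $1$. It is a stopping time for the right-continuous filtration of the
noise. By Lemma \ref{l:exact}, $\phi_J=GF_J(\phi_J)$ before that time. The next lemma is the
one place where we need $\beta$ to be large.

\begin{lem}\label{l:tau}
If $n\ge C\kappa^8$ with $C$ a large absolute constant, there is $c>0$ such that every tuned
flow satisfies $\P(\tau[F]<t)\le(t+L^{-2J-2})e^{-c/\lambda}$ for $t\le1$.
\end{lem}

\begin{proof}
By \eqref{e:param},
\[
q_j+2\gtrsim c_1c_2^3\,\kappa^{-2}n^{-3/4}(\lambda^{-1}+nj).
\]
If $n^{1/4}\kappa^{-2}$ is large enough, this gives $4^{-q_j}\lesssim e^{-2c/\lambda}L^{-8j}$.
Up to macroscopic time $1$, level $j$ is covered by $\lesssim L^{6j}$ unit balls. By
\eqref{e:rare}, the probability that $|F_j|_3$ exceeds $\eta$ there is
$\lesssim e^{-2c/\lambda}L^{-2j}$.

As long as $F_{j+1}$ has not been truncated, $F_j=\cT\widehat F_{j+1}$. Here
$|\widehat F_{j+1}|_\flat\lesssim\eta$, and $\widehat F_{j+1}$ vanishes at negative times.
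Since $\rho$ is bounded, $|F_j|_3(s,x)\lesssim\eta s$ for $s\ge0$. So there is an absolute
$s_*>0$ such that, before macroscopic time $t$, a level $j<J$ with $L^{2j}t<s_*$ cannot be
truncated unless a higher level is. Summing the probabilities over the other levels gives
$\lesssim(t+L^{-2J})e^{-2c/\lambda}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}, part 1]
Take a tuned flow $F$ started at level $N$, and define $\delta,\theta$ by $g=\delta^2$ and
$\nu=\theta(\eps L^N)^{-2}$. Lemma \ref{l:tune} gives $g^{-1}=\beta N+O(N^{4/5})$ and
$\nu=O(1/N)$, which are the stated asymptotics. Put $\Phi_\eps=\Phi[F]$ and $\tau_\eps=\tau[F]$.
Before $\tau_\eps$, the field $\Phi_\eps$ is a bounded mild solution of the equation for
$u_\eps$, so it equals $u_\eps$. Lemma \ref{l:tau} gives \eqref{e:tau}.

Fix $J$. For small $\eps$, let $F^{J,\eps}$ be a tuned flow with the noise $\zeta$, started at
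level $J<N$. Its parameters lie in a compact set. So any sequence $\eps\to0$ has a subsequence
along which they converge. By the central limit theorem for fields with finite range of
dependence, $\xi_J$ and its bulk version converge in law to their white noise counterparts.
The convergence is locally uniform, since Lemma \ref{l:avg} bounds the moments of their
derivatives.

The recursion \eqref{e:flow} is a fixed deterministic map. Hence $\Phi[F^{J,\eps}]$ is a
continuous function of $(\nu,g,\xi_J)$. Likewise, the coefficients of $\Loc\cN_j$ are means of
bounded continuous functions of $(\nu,g,\bar\xi_J)$. So along the subsequence,
$\Phi[F^{J,\eps}]$ converges in law to $\Phi[F^J]$, where $F^J$ is a \emph{tuned} white noise
flow started at level $J$. By \eqref{e:cauchy},
\[
\E\|\Phi_\eps-\Phi[F^{J,\eps}]\|_\alpha\le e_J,\qquad
\E\|\Phi[F^J]-\Phi^\lambda\|_\alpha\le e_J .
\]
The bounded Lipschitz distance between the laws of $\Phi_\eps$ and $\Phi^\lambda$ therefore has
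upper limit at most $2e_J$. Let $J\to\infty$.
\end{proof}

\subsection{The limit is not Gaussian}

We show that the upper tail of $X=\langle\Phi^\lambda_1,f\rangle$ is heavier than its variance
would allow for a Gaussian variable. Let $F^J$ be tuned white noise flows, and put
$X_J=\langle\Phi[F^J]_1,f\rangle$. Let $p\ge0$ be the function on $(0,1)\times\T^4$ with
$\langle Gh,f\rangle=\langle h,p\rangle$ for $h$ supported there, and let
$\sigma=\|p\|_{L^2}>0$. For each $\lambda$ we take $J$ large, and eventually let $J\to\infty$.

\begin{proof}[Proof of Theorem \ref{t:main}, part 2]
\emph{Step 1: typical values.} The proof of Lemma \ref{l:back} also gives $\phi_0=O(1)$ and
$\phi_0=G\xi_0+O(\lambda^{1/5})$. By that lemma, replacing $\phi_0$ by $G\xi_0$ and each
$\pi F_i(\phi_i)$ by $\xi_i$ in \eqref{e:series} changes $X_J$ by
$O(\sum_iL^{-i}\gamma_i^{1/5})$ in $L^2$. By \eqref{e:split}, the modified series is the
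rescaling of $G\xi_J$. Hence, as $\lambda\to0$, $X$ converges in law to a centred Gaussian
variable of variance $\sigma^2$.

\emph{Step 2: response to a large forcing.} Let $a>0$ be small and $h=ap\,e_1$. The equation
$v=G(|v|^2v+h)$ has a small solution up to time $1$. It is of the form $v_1e_1$ with
$v_1\ge aGp$. So $\langle v_1,f\rangle>a\sigma^2$, and we can choose $a'\in(a,2a)$ and $b$ with
\begin{equation}\label{e:ab}
a'\sigma^2<b<\langle v_1,f\rangle .
\end{equation}
Fix a level $j$, and let $h_j$ be the force at level $j$ that represents
$\lambda^{-1/2}\omega_{L^{-J}}*h$. Consider
\[
\phi_j=G\big(\pi F_j(\phi_j)+h_j\big)
\]
up to time $L^{2j}$. As $\lambda\to0$ we have $g_j/\lambda\to1$. By Lemma \ref{l:fixed}, on a
small ball whose radius does not depend on $j$ or $\lambda$,
\[
\sqrt\lambda\,\pi F_j(\phi/\sqrt\lambda)=\cU(\phi)+H(\phi)+o(1).
\]
Here $H$ collects the degrees $\ge4$. It is $O(\|\phi\|_\infty^4)$, with Lipschitz constant
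$O(\|\phi\|_\infty^3)$. The term $o(1)$ and its Lipschitz constant tend to $0$ in probability,
uniformly in large $J$.

With probability tending to $1$, the equation is thus a contraction on a ball
$\sqrt\lambda\|\phi_j\|_\infty\le O(aL^{-j})$. The macroscopic field
$w=\sqrt\lambda L^j\phi_j(L^j\cdot)$ solves
\[
w=G\Big(\omega_{L^{-j}}*\big(|\tilde w|^2\tilde w\big)+\omega_{L^{-J}}*h\Big)+O(L^{-j})+o(1),
\qquad\tilde w=\omega_{L^{-j}}*w .
\]
So $w$ is uniformly close to $v$, if $j$ is large and then $\lambda$ is small.

Define $\phi_i$, $i>j$, by \eqref{e:recon}, and let $\tilde\Phi=L^J\phi_J(L^J\cdot)$. As in
\eqref{e:series}, the levels $i>j$ contribute $O(\sum_{i>j}L^{-i}\sqrt\lambda R_i)$ to
$\sqrt\lambda\langle\tilde\Phi_1,f\rangle$. This tends to $0$ as $j\to\infty$, uniformly in
$\lambda$. Hence, for a large fixed $j$,
\[
\P\big(\sqrt\lambda\langle\tilde\Phi_1,f\rangle>b\big)\to1\qquad(\lambda\to0).
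\]
By Lemma \ref{l:exact}, on the event $\{\tau[F^J]=1\}$ the field $\phi_J$ solves the starting
equation $\phi=GF_J(\phi)$, with the white noise $\xi$ replaced by
\[
\xi+\lambda^{-1/2}h',\qquad h'=(\rho^{(J-j)})_{L^{-j}}*h .
\]
For $j$ large, $\|h'\|_{L^2}\le a'\sigma$.

\emph{Step 3: the tail.} Let $\P'$ be the law of the shifted noise. By Cameron--Martin,
Cauchy--Schwarz and Lemma \ref{l:tau},
\[
\P'(\tau[F^J]<1)\le2e^{-c/2\lambda}e^{a'^2\sigma^2/2\lambda}.
\]
This tends to $0$ if $a$ is small. Bounded solutions of the starting equation are unique. So
Step 2 gives $\P'(\sqrt\lambda X_J>b)\ge\frac12$ for small $\lambda$. By the Neyman--Pearson
lemma, an event of $\P'$-probability at least $\frac12$ has $\P$-probability at least that of
a standard Gaussian variable exceeding $a'\sigma/\sqrt\lambda$. Letting $J\to\infty$,
\begin{equation}\label{e:tail}
\P(\sqrt\lambda X\ge b)\ge\exp\Big(-\frac{a'^2\sigma^2+o(1)}{2\lambda}\Big).
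\end{equation}
Suppose that, along a sequence $\lambda\to0$, the law of $X$ is within $e^{-\vartheta/\lambda}$
of a Gaussian law. By Step 1, the mean of that law tends to $0$ and its variance to $\sigma^2$.
It then gives $[b/\sqrt\lambda,\infty)$ the mass
\[
\exp\Big(-\frac{b^2/\sigma^2+o(1)}{2\lambda}\Big).
\]
By \eqref{e:ab}, this is negligible compared with \eqref{e:tail}. If we choose $a$ with
$2a^2\sigma^2<\vartheta$, then so is $e^{-\vartheta/\lambda}$. This is a contradiction.
\end{proof}

\begin{rmk}
Step 2 also identifies the nonlinearity that survives. The bare coupling $\delta^2$ tends to
$0$ with $\eps$. Nevertheless, for small $\lambda$, the response of the limit to a force of
size $\lambda^{-1/2}$ is governed by the cubic equation \eqref{e:phi4} with coupling $\lambda$.
\end{rmk}

\end{document}
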